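\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\en}{\mathrm{en}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sg}{\varsigma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\newcommand{\pa}[1]{\paragraph{\textmd{\textit{#1}}}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Blow-up for the Kirchhoff equation without external force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
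\maketitle

\begin{abstract}
We prove that the classical Kirchhoff equation, on an interval or on any bounded domain, has solutions that start from smooth data and blow up in finite time. There is no forcing term. The data belong to a Gevrey class, and they are dense in the energy space.

Blow-up occurs for every smooth positive nonlinearity, except those of the form $(a+b\sigma)^{-2}$, for which Pohozaev proved global existence.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35B44, 35L72, 35L90, 37J40.
\end{abstract}

\section{Introduction}

Throughout the paper $A$ is a positive self-adjoint operator in a real Hilbert space $H$, and $m:[0,+\infty)\to(0,+\infty)$ is of class $C^\infty$. We study the equation
\begin{equation}\label{K}
u''(t)+m\left(|A^{1/2}u(t)|^2\right)Au(t)=0 .
\end{equation}
The model case is Kirchhoff's equation for strings and membranes,
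\begin{equation}\label{Kc}
u_{tt}-\Big(1+\int_\Omega|\nabla u|^2\,dx\Big)\Delta u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}

\pa{Local and global existence results}
Data in $D(A^{3/4})\times D(A^{1/4})$ generate a unique local strong solution, that is, a solution for which $(u,u')$ is continuous in this space \cite{Be,AP}. It is global for analytic or quasi-analytic data \cite{Be,Ni}, for small data in dispersive settings \cite{GH}, and for suitably lacunary data \cite{GGgap}. Whether all smooth solutions of (\ref{Kc}) are global is a question that goes back to Bernstein's paper of 1940.

The nonlinearities $m(\sigma)=(a+b\sigma)^{-2}$, with $a>0$ and $b\ge0$, are exceptional. For them Pohozaev \cite{Po} proved that all data in $D(A)\times D(A^{1/2})$ generate global solutions. Their equations have infinitely many conservation laws \cite{BM,CKV}, including one for each eigenvalue \cite{BHMP}.

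\pa{Transfer of energy and forced blow-up}
Baldi and Haus \cite{BH} computed the normal form of the classical equation on tori, and found that the first exchanges of energy come from triples of frequencies with $\lambda_1+\lambda_2=\lambda_3$. Baldi, Giuliani, Guardia and Haus \cite{BGGH} used these resonances to produce small chaotic oscillations of Sobolev norms.

The closest results to ours are due to Ghisi and Gobbino. In \cite{GGroad} they assumed a heteroclinic connection between two simple modes, and deduced blow-up for (\ref{K}) with an external force, for operators having a suitable geometric sequence of eigenvalues. In the recent preprint \cite{GGbill} they construct such a connection for a specially designed $m$ with two narrow peaks. Both papers leave open the removal of the force, and neither gives blow-up for $m(\sigma)=1+\sigma$ or on a prescribed domain.

\pa{Our result}
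We obtain blow-up with no force and no heteroclinic assumption. The nonlinearity is any one outside Pohozaev's family, and the operator can be the Dirichlet Laplacian of any bounded open set. In particular, the question above has a negative answer, already for the string.

\pa{Overview of the technique}
We fix a small $\alpha>0$ and a large integer $R$. At stage $k$, a mode with frequency about $R^k$ and energy $R^{-\alpha k}$ gives the fraction $R^{-\alpha}$ of its energy to a mode with frequency about $R^{k+1}$. The durations of the stages are summable. There are three ingredients.
\begin{itemize}
\item The mode with frequency $R^k$ is unstable with respect to a nearby \emph{companion} mode. We call this pair the \emph{engine}. After averaging it has an explicit homoclinic orbit, and we call an excursion along this orbit a \emph{pulse}.
\item Each pulse moves a little energy between neighbours in a \emph{ladder} of modes with frequencies about $R^k,2R^k,\dots,R^{k+1}$. The direction of each exchange depends on the time of the pulse.
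\item The energy left at low frequencies by earlier stages splits the homoclinic orbit. These slow modes, the \emph{clocks}, determine the times at which a pulse can bring the engine back to rest. Among these times we always find one at which the relevant exchanges have the directions we want.
\end{itemize}
The last two effects are proportional to $(m^{-1/2})''$, which vanishes identically exactly in Pohozaev's case.

Drifting by well-timed homoclinic excursions is Arnold's mechanism \cite{Ar}, and the splitting is measured by Melnikov's method \cite{Me}. Passing energy through successive groups of modes is the scheme of \cite{CKSTT}, and of \cite{GGroad}, from which we also take the idea of rescaled transfers with summable durations.

\pa{Structure of the paper}
Section~\ref{sec:st} contains the statements, and Section~\ref{sec:pf} the proof of the main theorem.

\section{Statements}\label{sec:st}

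\begin{defn}[Bounded gaps]
The operator $A$ has \emph{bounded gaps} if there is $G>0$ such that every interval of length $G$ in $(0,+\infty)$ contains a number $\lambda$ whose square is an eigenvalue of $A$.
\end{defn}

\begin{defn}[Gevrey spaces]
For $r,s>0$ we denote by $\mathcal G_{r,s}(A)$ the domain of $\exp\big(\frac r2A^{1/(2s)}\big)$, with the graph norm. It is contained in the domain of every power of $A$.
\end{defn}

\begin{thm}[Blow-up without external force]\label{thm:main}
There is an absolute constant $\alpha_0\in(0,1)$ such that the following holds whenever $0<\alpha\le\alpha_0$ and $1/\alpha$ is an integer.

Let $A$ have bounded gaps, and let $v_0,v_1$ be finite linear combinations of eigenvectors. Set $Q:=m^{-1/2}$ and $\sigma_0:=|A^{1/2}v_0|^2$, and assume that
\begin{equation}\label{hp}
Q'(\sigma_0)\ne0\qquad\text{and}\qquad Q''(\sigma_0)\ne0 .
\end{equation}
Then for every $\varepsilon>0$ there are $T\in(0,\varepsilon)$ and a solution $u$ of (\ref{K}) such that
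\begin{gather}
u\in C^2\left([0,T),\mathcal G_{r,s}(A)\right)\qquad\forall r>0,\quad\forall s>\alpha^{-2},\label{th:reg}\\
|A^{1/2}(u(0)-v_0)|+|u'(0)-v_1|<\varepsilon,\label{th:near}\\
\lim_{t\to T^-}\left(|A^{\beta}u'(t)|^2+|A^{\beta+1/2}u(t)|^2\right)=+\infty\qquad\forall\beta>\alpha/4 .\label{th:bu}
\end{gather}
\end{thm}

Taking $\beta=1/4$, we see that $u$ cannot be continued as a strong solution.

\begin{cor}[The classical equation]
Let $\Omega\subset\mathbb R^d$ be a nonempty bounded open set. The Gevrey data whose strong solution to (\ref{Kc}) blows up in finite time are dense in $H^1_0(\Omega)\times L^2(\Omega)$.
\end{cor}

\begin{proof}
For $m(\sigma)=1+\sigma$, condition (\ref{hp}) holds at every $\sigma_0\ge0$. The Dirichlet Laplacian has a basis of eigenvectors. If $0\ne\psi\in C_c^\infty(\Omega)$ and $\xi\ge1$, then $\|(A-\xi^2)(\psi e^{\ii\xi x_1})\|\le C\xi\|\psi\|$. Hence there is an eigenvalue $\lambda^2$ with $|\lambda-\xi|\le C$, and $A$ has bounded gaps.
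\end{proof}

\begin{cor}[Characterization of global solvability]
Let $A$ have bounded gaps. All data in $\bigcap_nD(A^n)$ generate global strong solutions of (\ref{K}) if and only if $m(\sigma)=(a+b\sigma)^{-2}$ with $a>0$ and $b\ge0$.
\end{cor}

\begin{proof}
Sufficiency is Pohozaev's theorem. For any other $m$ the function $Q$ is not affine. On an interval where $Q''\ne0$, the function $Q'$ vanishes at most once. So (\ref{hp}) holds for a suitable multiple $v_0$ of an eigenvector.
\end{proof}

\begin{rmk}[What is not proved]
The Gevrey exponent in (\ref{th:reg}) is large. The forced examples of \cite{GGroad,GGbill} reach every $s>1$ and every $\beta>0$, and we do not know whether this is possible without a force. Our data for (\ref{Kc}) can have arbitrarily small energy, but they are large in $D(A^{3/4})\times D(A^{1/4})$. Operators with purely continuous spectrum are not covered.
\end{rmk}

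\section{Proof of the main result}\label{sec:pf}

\subsubsection*{Complex variables and almost conserved quantities}

The quantity $\sigma:=|A^{1/2}u|^2$ will stay as close to $\sigma_0$ as we wish. We may therefore assume that $m$ is positive and smooth on $\mathbb R$, and constant outside a compact set. Until the last step, solutions have finitely many components $u_j$ along orthonormal eigenvectors, with eigenvalues $\lambda_j^2$. Such solutions are global, and conservation of energy bounds them in $D(A^{1/2})\times H$.

We write a dot for the derivative in the original time. We set $c:=m(\sigma)^{1/2}$ and use a new time $t$, with $\dot t=c$; primes now denote $d/dt$. Let $b_*:=-Q_\sigma(\sigma_0)/4$, let $\sg$ be its sign, and define
\[
z_j:=|b_*|^{1/2}\left(\lambda_jc^{1/2}u_j+\ii\sg c^{-1/2}\dot u_j\right),\qquad
\rho:=b_*\int_{\sigma_0}^{\sigma}m^{1/2},\qquad
g(\rho):=\frac{Q_\sigma(\sigma)}{Q_\sigma(\sigma_0)} .
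\]
Then $g(0)=1$, and $g_\rho(0)\ne0$ by (\ref{hp}). With $E_j:=|z_j|^2$ and $Z_j=X_j+\ii Y_j:=z_j^2$, equation (\ref{K}) gives
\begin{equation}\label{z}
z_j'=-\ii\sg\lambda_jz_j+2g(\rho)P\,\overline{z_j},\qquad \rho'=P:=\sum_p\lambda_pY_p ,
\end{equation}
because $c'/(2c)=2gP$. A mode that is nonzero initially never vanishes, and
\begin{equation}\label{EXY}
E_j'=4gPX_j,\qquad X_j'=2\sg\lambda_jY_j+4gPE_j,\qquad Y_j'=-2\sg\lambda_jX_j .
\end{equation}
If $\lambda_j$ differs from all other frequencies in use, we set
\begin{equation}\label{Kj}
K_j:=\sg Y_j^2+2\sg\sum_{p\ne j}\frac{\lambda_p^2(E_jE_p-X_jX_p)-\lambda_j\lambda_pY_jY_p}{\lambda_p^2-\lambda_j^2},\qquad J_j:=E_j+gK_j .
\end{equation}
By (\ref{EXY}), the numerator has derivative $-2\sg\lambda_p(\lambda_p^2-\lambda_j^2)X_jY_p$. This gives the exact identities
\begin{equation}\label{J}
K_j'=-4PX_j,\qquad J_j'=g_\rho PK_j,\qquad (J_j/g)'=(1/g)_\rho PE_j .
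\end{equation}
In Pohozaev's case $g$ is constant, and the $J_j$ are first integrals of the kind found in \cite{BHMP}.

\subsubsection*{Choice of the modes}

We choose first $\alpha$ below an absolute constant, then a large integer $R$, and finally a large integer $k_0$. The construction is truncated at an arbitrary level $\bar k>k_0$. The constants in $C$, $O(\cdot)$, $\asymp$ may depend on $R$, but not on $k_0$, $\bar k$, or the stage $k\ge k_0$. Those in $C_*$, $O_*(\cdot)$, $\asymp_*$ are also independent of $R$. The symbol $o(\cdot)$ refers to $k_0\to\infty$, uniformly in $k$ and $\bar k$.

We set
\[
\eta_k:=R^{-\alpha k},\qquad \omega_k:=R^k\eta_k,\qquad T_k:=\eta_k^{-1-3\alpha}/\omega_k=R^{-(1-2\alpha-3\alpha^2)k}.
\]
Stage $k$ is the interval $[t_k,t_{k+1}]$, where $t_{k_0}:=0$ and $t_{k+1}:=t_k+T_k$. Note that $t_\infty:=\lim t_k=o(1)$. We define the detunings
\[
d_1:=R^{2-\alpha/2},\qquad d_i:=R^{2-\alpha}\ \ (i\ge2\text{ even}),\qquad d_i:=R^{2-3\alpha/4}\ \ (i\ge3\text{ odd}),
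\]
and the numbers $\Lambda_k:=R^k-(d_1+\dots+d_{R-1})\,\omega_k/(R-R^{1-\alpha})$. They satisfy
$\Lambda_{k+1}=R\Lambda_k+(d_1+\dots+d_{R-1})\omega_k$. Since $A$ has bounded gaps, for $k\ge k_1:=\lfloor k_0/2\rfloor$ we can choose modes $(k,1),\dots,(k,R)$ and $(k,*)$, where $(k,R)$ is the same mode as $(k+1,1)$, with
\begin{equation}\label{freq}
\lambda_{k,i}=i\Lambda_k+(d_1+\dots+d_{i-1})\omega_k+O(1),\qquad \lambda_{k,*}=\Lambda_k+\sg\omega_k+O(1).
\end{equation}
The modes $(k,*)$ are the companions. \emph{Level} $k$ consists of $(k,1),\dots,(k,R-1)$ and $(k,*)$. The finitely many modes that carry $(v_0,v_1)$ form the \emph{background}.

During stage $k$, the nonzero modes are the background and those in the following table. We write $w:=z_{k,*}/z_{k,1}$ and $E_\en:=E_{k,1}+E_{k,*}$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
clocks & $(l,1)$, \ $k_1\le l<k$ & $\eta_l/2\le E\le2\eta_l$\\
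spent modes & $(l,2),\dots,(l,R-1),(l,*)$, \ $k_0\le l<k$ & $E\le\eta_l^3$\\
engine & $(k,1),(k,*)$ & $|E_\en-\eta_k|\le3\eta_{k+1}$, \ $|w|\le2$\\
ladder & $(k,2),\dots,(k,R)$ & $\sum E\le2\eta_{k+1}$\\
seeds & $(l,2),\dots,(l,R)$, \ $k<l\le\bar k$ & $E\le\exp(-\eta_l^{-\alpha}/2)$
\end{tabular}
\end{center}
We call $\B_k$ the region defined by the last column. We often treat the engine as one mode, with $\lambda_\en:=\lambda_{k,1}$, and with $Z_\en,K_\en,J_\en$ defined by summing over its two members.

All our solutions have background data $(v_0,v_1)$ and uniformly bounded energy. So at any time $t\le t_\infty$ at which a solution is in $\B_k$, we have
\begin{equation}\label{sigma}
\sigma-\sigma_0=O(t_\infty+\eta_{k_1})=o(1),\qquad g=1+o(1),\qquad |g_\rho|\asymp_*1 .
\end{equation}
Summing geometric series, we find in $\B_k$, for every $\Lambda\ge1$,
\begin{equation}\label{sums}
\sum_{\lambda_j\le\Lambda}\lambda_jE_j\le C\Lambda^{1-\alpha},\qquad
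\sum_{\lambda_j\ge\Lambda}E_j\le C\Lambda^{-\alpha},\qquad
\sum_j\lambda_jE_j\le3\omega_{k+1}.
\end{equation}
If $j$ is not in the background and $p\neq j$, then $|\lambda_p-\lambda_j|\ge\max\{\lambda_p,\lambda_j\}/C$, unless the two modes are $(l,1)$ and $(l,*)$. The terms of $K_\en$ that involve only the engine add up to $\sg(E_\en^2-X_\en^2)$. Therefore
\begin{equation}\label{Ksize}
\frac{K_j}{E_j}=\begin{cases}O(\eta_l)&\text{for non-companion modes of level }l<k,\\ O(\eta_k)&\text{for }j=\en,\text{ the ladder and the seeds.}\end{cases}
\end{equation}

When $k$ is fixed we abbreviate
\[
\eta:=\eta_k,\quad\omega:=\omega_k,\quad\nu_j:=\lambda_j/\omega,\quad L:=\lceil\log_2(1/\eta)\rceil,\quad\kappa:=\eta^{100\alpha},\quad\chi:=\omega^{-\alpha}=\eta^{1-\alpha}.
\]

\subsubsection*{Slow modes}

\begin{lemma}[Modes left behind]\label{lem:slow}
Let a solution stay in $\B_k$ on an interval $I\subseteq[t_k,t_{k+1}]$, and let $\Delta$ denote increments over $I$.
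\begin{enumerate}
\item[(a)] A spent companion satisfies $|\Delta\log E_{l,*}|\le C_1\omega_l|I|+C\eta^{1-3\alpha}$, with $C_1$ independent of $R$.
\item[(b)] A clock, or a spent mode that is not a companion, with $\lambda_j\le\eta^{11\alpha}R^k$ satisfies $|\Delta\log J_j|\le C\eta^{2\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_1\le l<k$. In $\sigma=\sum\lambda_j^2u_j^2$, the part due to the background and the levels up to $l$ has derivative $O_*(\omega_l)$, and the rest has size $O_*(\eta_l)$. So $\osc\sigma=O_*(\eta_l)$ on subintervals of length at most $R^{-l}$. Taking the largest $l$ with $R^{-l}\ge T_k$, we get $\osc_I\sigma=O(\eta^{1-3\alpha})$.

(a) On a subinterval of length at most $R^{-l}$, freeze $c$ at its initial value $c_0$, in the spirit of \cite{CDS}. For $j=(l,*)$, the quantity $|b_*|(c_0\lambda_j^2u_j^2+\dot u_j^2/c_0)$ equals $E_j(1+O_*(\osc\sigma))$, and its logarithmic derivative is $O_*(\lambda_j\osc\sigma)$. Hence $\log E_j$ changes by $O_*(\osc\sigma)$. Now divide $I$ into intervals of length $R^{-l}$ and one shorter interval.

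(b) Let $\rho_0$ be the initial value of $\rho$, let $g_0:=g(\rho_0)$, and let $V:=\int_{\rho_0}^\rho(g-g_0)=O(\eta^{2-6\alpha})$. By (\ref{EXY}) and (\ref{J}),
\[
(E_j+g_0K_j-4VX_j)'=-4VX_j'=O\left(\eta^{2-6\alpha}(\lambda_j+\omega)\right)E_j .
\]
The differentiated quantity is $J_j(1+O(\eta^{1-3\alpha}))$, and $(\lambda_j+\omega)T_k\le2\eta^{8\alpha-2}$.
\end{proof}

\subsubsection*{Averaging}

In this subsection and the next two, time is measured in the unit $1/\omega$. Thus $\nu_j$ replaces $\lambda_j$ in (\ref{z}) and (\ref{EXY}), $P=O(1)$, $\nu_\en\sim1/\eta$, and the stage has length $\eta^{-1-3\alpha}$.

As coordinates $\mathbf y$ we use $x:=\Re w-\Im w$ and $y:=\Re w+\Im w$, the variable $\rho$, and the pairs $\log E_j$, $\varphi_j:=\arg z_j+\sg\nu_jt$. The engine contributes a single pair, namely $\log E_\en$ and $\varphi_\en:=\varphi_{k,1}$. For a tangent vector $\zeta$, we write $\delta F$ for the derivative of a function $F$ along $\zeta$ at fixed time. The norm $\|\zeta\|$ is the maximum of the moduli of the components, after multiplying by $R^2$ the component $\delta\rho$ and the components $\delta\log E_j$ of the engine and the ladder.

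Let $S:=g\nu_\en E_\en=1+O_*(R^{-\alpha})$. The \emph{averaged field} $\X$ is given by
\begin{equation}\label{avg}
\rho'=E_\en'=0,\qquad w'=-\ii w-2S\,\frac{1+w^2}{1+|w|^2}\Im w,\qquad\varphi_\en'=-S\,\frac{\Re(1+w^2)}{1+|w|^2},
\end{equation}
by $(\frac12\log E_j+\ii\varphi_j)'=-\ii g\nu_{l,1}Z_{l,1}\overline{z_j}/z_j$ for a spent companion $j=(l,*)$, and by $E_j'=0$, $\varphi_j'=-g\nu_jE_j$ for all other modes.

In $\B_k$ we have $\nu_jE_j=O_*(R^{1-\alpha})$ on the ladder, and $\nu_jE_j=O_*(R^{\alpha-1})$ outside the engine and the ladder. Because of the weights, for large $R$ we have $\|D\X\|\le\Gamma$ with an \emph{absolute} constant $\Gamma$, and
\begin{equation}\label{DX}
D\X=\operatorname{diag}(1,-1,0,\dots,0)+O_*(R^{-\alpha}+|w|).
\end{equation}
We call \emph{passive} all coordinates other than $x,y,\varphi_\en$. Under $\X$ they solve a closed system, whose Jacobian is $O_*(R^{-\alpha})$.

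\begin{lemma}[Averaging]\label{lem:avg}
Let a solution stay in $\B_k$ on $[t,t']$, with $t'-t\le1$, and let $\zeta$ solve the linearized equation along it. Then
\[
\mathbf y(t')-\mathbf y(t)=\int_t^{t'}\X+O(\eta^{1/3}),\qquad
\zeta(t')-\zeta(t)=\int_t^{t'}D\X\,\zeta+O(\eta^{1/3}\|\zeta(t)\|).
\]
In the $x$ and $y$ components of the first formula the error is $O(\eta^{1/3}|w(t)|)$.
\end{lemma}

\begin{proof}
The exact equations are $\rho'=P$, $(\log E_\en)'=4gPX_\en/E_\en$, and
\[
(\log z_j+\ii\sg\nu_jt)'=2gP\frac{\overline{z_j}}{z_j},\qquad
w'=-\ii(1+O(\eta))w+2gP\,\frac{\overline{z_{k,1}}}{z_{k,1}}(\overline w-w).
\]
Remove from $P$ the spent modes, the seeds, and the modes with $\nu_p\le\eta^{-1/2}$, and replace $\nu_{k,*}$ by $\nu_\en$ in $P$. By (\ref{sums}) and the table, this changes the field and its Jacobian by $O(\eta^{(1-\alpha)/2})$. The same holds for the corresponding terms of $\X$.

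Since $Z_\en=(1+w^2)Z_{k,1}$, each remaining mode $p$ contributes terms $f(\mathbf y)e^{\ii\Omega t}$, where $f$ and its first two derivatives are $O(\nu_pE_p)$. Here $\Omega=\pm2\nu_p$ in the equation for $\rho$, and $\Omega=\pm2(\nu_j\pm\nu_p)$ in the equations for mode $j$. The terms with $\Omega=\pm2(\nu_j-\nu_p)$, where $j$ is $p$ or its companion, are those of $\X$. All others have $|\Omega|\ge\eta^{-1/2}/C$.

We have $\mathbf y'=O(1)$ and $\zeta'=O(\|\zeta\|)$. One integration by parts therefore bounds the integrals of $fe^{\ii\Omega t}$ and of $Df\,\zeta e^{\ii\Omega t}$ as required, and we can sum over $p$ by (\ref{sums}). The last claim holds because every term in the equation for $w$ vanishes at $w=0$.
\end{proof}

\pa{The engine near rest}
Suppose that $|w|=O(\kappa)$. By Lemma~\ref{lem:avg} and (\ref{DX}), in one unit of time $\zeta$ is multiplied by $\operatorname{diag}(e,e^{-1},1,\dots,1)$, with error at most $10^{-3}\|\zeta\|$. Likewise $(x,y)$ becomes $(ex,y/e)$, with error at most $10^{-3}\max\{|x|,|y|\}$. So one unit of time has the following effects.
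\begin{itemize}
\item[(C1)] If $|x|\ge|y|$, this inequality persists, $x$ keeps its sign, and $|x|$ at least doubles. If $|x|\le|y|$, then $y$ is multiplied by a factor in $[1/3,1/2]$, and the new $|x|$ is at most three times the old $|y|$.
\item[(C2)] The \emph{cone} $\{\|\zeta\|=|\delta x|\}$ is invariant, and in it $|\delta x|$ at least doubles. If the new vector is not in the cone, its norm is at most $1.001$ times the old one.
\end{itemize}
A smooth one-parameter family of solutions is \emph{admissible at time $t$} if it is parametrized by $x(t)\in[-\eta^3,\eta^3]$, if $|y(t)|\le\eta^3$, and if its tangent vectors at time $t$ lie in the cone. By (C1) and (C2), as long as we remain in $\B_k$, such a family contains one that is admissible at time $t+1$.

\pa{Pulses}
Let $(a,b):=(g\nu_\en)^{1/2}e^{\ii\sg\nu_\en t}(z_{k,1},z_{k,*})$. Then (\ref{avg}) reads
\[
a'=-\ii(a^2+b^2)\overline a,\qquad b'=-\ii b-\ii(a^2+b^2)\overline b,\qquad |a|^2+|b|^2=S .
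\]
With $\mu:=(2S-1)^{1/2}$, substitution shows that
$2^{-1/2}e^{-\ii St-\ii\pi/4}(1+\ii\mu\tanh\mu t,\ -\ii\mu\sech\mu t)$
is a solution. On it $w=W(t)$ and $a^2+b^2=e^{-2\ii St}B(t)$, where
\[
W(t):=\frac{-\ii\mu\sech\mu t}{1+\ii\mu\tanh\mu t},\qquad B(t):=\mu\tanh\mu t-\ii(1-S).
\]
As $t\to-\infty$, the point $W$ has $x\asymp e^{\mu t}$ and $y/x=O_*(R^{-\alpha})$. As $t\to+\infty$, it has $-y\asymp e^{-\mu t}$ and $x/y=O_*(R^{-\alpha})$. We also need the integrals
\begin{equation}\label{FT}
\int_{\mathbb R}B'e^{\ii\Theta t}dt=\Phi(\Theta):=\frac{\pi\Theta}{\sinh(\pi\Theta/2\mu)},\qquad
\Big|\int_{\mathbb R}(B^2)'e^{\ii\Theta t}dt\Big|=|\Theta-2(1-S)|\,\Phi(\Theta).
\end{equation}

Consider an interval $[s_0,s_3]$ of length at most $10L$ on which a solution is in $\B_k$. A superscript $0$ denotes values at a \emph{frozen state}, by which we mean a state within $O(\eta^3)$ of $\mathbf y(s_0)$. Set $\Omega_j:=\nu_j(\sg+gE_j)$. By Lemma~\ref{lem:avg}, the quantities $\rho$ and $S$ stay within $O(\eta^{1/4})$ of their frozen values. For all modes except the engine and the spent companions we also have
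\begin{equation}\label{Zj}
Z_j(t)=Z_j^0e^{-2\ii\Omega_j^0(t-s_0)}\left(1+O(\eta^{1/4})\right).
\end{equation}
From now on $\mu$, $W$, $B$ are computed with $S^0$. We say that the interval \emph{has a pulse at $\tau$}, where $\tau\in[s_0+L,s_3-L]$, if
\begin{equation}\label{Zen}
Z_\en(t)=Z_\en^0e^{-2\ii\Omega_\en^0(t-s_0)}\left(\frac{B(t-\tau)}{B(-\infty)}+O(\kappa)\right)\qquad\forall t\in[s_0,s_3],
\end{equation}
and $w^0=O(\kappa)$. We say that it is \emph{quiet} if $w=O(\kappa)$ throughout. In that case, by Lemma~\ref{lem:avg}, formula (\ref{Zen}) holds with the fraction replaced by $1$.

\subsubsection*{The effect of a pulse}

\begin{prop}[Exchange of energy]\label{prop:ex}
Let $j$ be the engine, or a non-companion mode with $\lambda_j>\eta^{11\alpha}R^k$. There is a function $\widehat E_j=J_j(1+O(\eta^{1/2}))$ on $\B_k$ such that, over an interval that is quiet or has a pulse,
\begin{equation}\label{incr}
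\Delta\log\widehat E_j=\eta\,\Pi_j+O(\eta^{1+9\alpha}).
\end{equation}
On a quiet interval all $\Pi_j$ vanish. For a pulse at $\tau$, let $e_1:=\widehat E_\en(s_0)/\eta$ and $e_i:=\widehat E_{k,i}(s_0)/\eta$ for $2\le i\le R$. Then
\begin{equation}\label{Pi}
\begin{gathered}
\Pi_{k,i}=i\,(U_{i-1}e_{i-1}-U_ie_{i+1})\quad(2\le i\le R),\\
e_1\Pi_\en=-\sum_{i=2}^Re_i\Pi_{k,i},\qquad \Pi_{k-1,R-1}=-U_0,
\end{gathered}
\end{equation}
where the term with $U_R$ is omitted, and all other $\Pi_j$ vanish. Here
\[
U_i=a_i\sin(\Theta_i\tau+\psi_i)\qquad(0\le i\le R-1),
\]
where $a_i,\Theta_i,\psi_i$ depend only on $s_0$ and the frozen state. With $d_0:=R^{\alpha-1}d_{R-1}$, they satisfy
\begin{equation}\label{ai}
\Theta_i=2d_i+O_*(R^{1-\alpha}),\qquad a_i\asymp1,\qquad a_1\le R^{-2}a_2 .
\end{equation}
When $k=k_0$ the index $i=0$ is absent.
\end{prop}

\begin{proof}
We integrate $(\log J_j)'=g_\rho PK_j/J_j$. By (\ref{Ksize}) we have $K_j/E_j=O(\eta^{1-\alpha})$. So we may replace $J_j$ by $E_j$ in the denominator, freeze $g_\rho$, and replace $\lambda_{k,*}$ by $\lambda_\en$ in $P$ and in the terms of $K_j$ that couple the engine with another mode.

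Next we keep, in the sums defining $P$ and $K_j$, only the engine, the ladder, and the clocks with $\lambda_p\ge\eta^{30\alpha}R^k$. By (\ref{sums}), the modes below this threshold contribute $O(\eta^{29\alpha})$ to $P$, and $O(\omega\eta^{29\alpha}/\lambda_j)=O(\eta^{1+18\alpha})$ to $K_j/E_j$. The other discarded modes contribute $O(\eta^{3/2})$ to both. This includes the companion of $j$ when $j=(l,1)$ is a clock, which contributes $O(\eta_l^3/\eta_l)$ to $K_j/E_j$. All these errors fit in (\ref{incr}).

\pa{Resonant terms}
Introduce negative indices by $Z_{-p}:=\overline{Z_p}$, $\nu_{-p}:=-\nu_p$, $\Omega_{-p}:=-\Omega_p$. With sums over the retained modes and both signs,
\[
P=\frac1{2\ii}\sum_q\nu_qZ_q,\qquad K_j=\widetilde K_j-\sg\Re\sum_{p\ne-j}\frac{\nu_p}{\nu_p+\nu_j}Z_jZ_p ,
\]
where $\widetilde K_j$ is a combination of the $E_jE_p$ and of $|Z_j|^2$. So $PK_j/E_j$ is a sum of terms $f(t)e^{\ii\Omega t}$, with $|\Omega|=2|\nu_q|$ or $|\Omega|=2|\nu_j+\nu_p+\nu_q|$, and the sum of all $\sup(|f|+|f'|)$ is $O(\eta^{1-\alpha})$.

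Recall that $\lambda_{l,i}=iR^l+O(\omega_l)$. Looking at digits in base $R$, we see that one of the integers $iR^l$ is the sum of two others only for the \emph{triads} $(l,i),(l,i'),(l,i+i')$ with $i+i'\le R$. Every term that does not come from a triad has $|\Omega|\ge\eta^{30\alpha-1}/C$. By parts, these terms contribute $O(L\eta^{2-31\alpha})$.

For a triad, $\nu_p+\nu_j=-\nu_q(1+O(\eta^{1/2}))$. Symmetrizing in $p$ and $q$, we are left with the integral of
\begin{equation}\label{res}
-\frac{\sg g_\rho}4\,\nu_j\Im\sum_{(p,q)}F_{pq},\qquad F_{pq}:=\frac{Z_jZ_pZ_q}{E_j}.
\end{equation}
The sum runs over the $O(1)$ ordered signed pairs that complete a triad with $j$, and $\nu_jF_{pq}=O(\eta)$.

\pa{Integration of the resonant terms}
By (\ref{freq}), the mismatch $\lambda_{l,i+i'}-\lambda_{l,i}-\lambda_{l,i'}$ equals $d_i\omega_l+O(1)$ if $i'=1$. It equals $(-d_1+O_*(R^{2-3\alpha/4}))\omega_l$ if $i,i'\ge2$, because $d_2,d_3,\dots$ has period two. The nonlinear shifts $g\lambda E$ of the three modes are only $O_*(R^{1-\alpha}\omega_l)$. Hence $\Theta:=-2(\Omega_j+\Omega_p+\Omega_q)$ satisfies $|\Theta|\ge\omega_l/\omega\ge\eta^{11\alpha}/C$.

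Insert (\ref{Zj}) and (\ref{Zen}) in $F=F_{pq}$, and integrate by parts:
\[
\nu_j\int_{s_0}^{s_3}F=\Big[\frac{\nu_jF}{\ii\Theta}\Big]_{s_0}^{s_3}-\frac{\nu_jF^0}{\ii\Theta^0}\,e^{\ii\Theta^0(\tau-s_0)}\int_{\mathbb R}D'(t)e^{\ii\Theta^0t}dt+O(\eta^{1+9\alpha}).
\]
Here $D$ is the product of one factor $B/B(-\infty)$, or its conjugate, for each occurrence of the engine in the triad. On a quiet interval, or if the engine does not occur, $D=1$. The expression in brackets is a function of the state, of size $O(\eta^{1-11\alpha})$. We define $\log\widehat E_j$ by subtracting these functions from $\log J_j$, combined as in (\ref{res}).

The engine occurs in the following cases only. The first is the triad $(k-1,1)$, $(k-1,R-1)$, $\en$, when $j=(k-1,R-1)$; it gives $U_0$. The others are the triads $\en$, $(k,i)$, $(k,i+1)$, for $1\le i<R$, with the engine occurring twice if $i=1$. By (\ref{res}), and since $\eta\nu_{k,i}=i+O(\eta)$, such a triad changes the three energies in the proportion $-1:-i:i+1$. We write the change of $e_{i+1}$ as $(i+1)\eta U_ie_ie_{i+1}$, which gives (\ref{Pi}).

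Finally, (\ref{FT}) and (\ref{sigma}) yield $a_0\asymp1$, $a_1\asymp_*\Phi(\Theta_1)$, and $a_i\asymp_*\Phi(\Theta_i)/\Theta_i$ for $i\ge2$. Since $\Phi$ decays exponentially and $\Theta_1-\Theta_2\ge R$, we obtain (\ref{ai}).
\end{proof}

\subsubsection*{Pulses with prescribed effect}

We call a solution \emph{safe} at time $s_0$ if it is in $\B_k$ and stays there during $[s_0,s_0+10L]$ for as long as $|w|\le2$.

\begin{prop}[One step]\label{prop:step}
Consider a family of safe solutions that is admissible at time $s_0$. Let $\mathcal I\subset\{0,\dots,R-1\}$ contain at most one even index $\ge2$ and at most one odd index $\ge3$, and prescribe a sign for each $i\in\mathcal I$.

Then there are $s_3\in[s_0+L,s_0+10L]$ and a subfamily, admissible at time $s_3$, with the following property. Each of its solutions stays in $\B_k$ and has a pulse in $[s_0,s_3]$, and for each $i\in\mathcal I$ the number $U_i$ has the prescribed sign and satisfies $|U_i|\ge a_i/2$.
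\end{prop}

\begin{proof}
By admissibility, one frozen state serves for the whole family.

\pa{The splitting function}
We write $*$ for $(k,*)$. The subscripts lo and hi denote sums over the modes with $\nu_p\le L$ and $\nu_p>L$, respectively. By (\ref{sums}), $\sum_{\rm lo}\nu_pE_p=O(L\chi)$ and $E_{\rm hi}=O(L^{-\alpha}\chi)=o(\chi)$. Define
\[
h:=\nu_\en\left(\frac{J_*}g-\frac\sg2(1/g)_\rho X_{\rm hi}E_*\right),\qquad
h_0:=\frac{S|w|^2}{1+|w|^2}-\frac{2S^2(\Im w)^2}{(1+|w|^2)^2}.
\]
We write $\mathcal O(\epsilon)$ for a function that is $O(\epsilon|w|^2)$ and whose derivative along any $\zeta$ is $O(\epsilon|w|\,\|\zeta\|)$.

The term $p=(k,1)$ of $K_*$ equals $-2\nu_\en E_{k,1}^2(\Im w)^2+\mathcal O(\eta^2)$, and the other terms add up to $\mathcal O(\eta^2)$. Moreover $\frac\sg2X_{\rm hi}'=P_{\rm hi}+2\sg gPE_{\rm hi}$ by (\ref{EXY}). Using the last identity in (\ref{J}), we find
\begin{equation}\label{h}
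h=g^{-2}h_0+\mathcal O(\eta^{1/2}),\qquad
h'=(1/g)_\rho P_{\rm lo}\,\nu_\en E_*+\mathcal O(L^{-\alpha}\chi)=\mathcal O(L\chi).
\end{equation}
The function $h_0$ vanishes on $W$. For $w=O(\kappa)$ we have
\begin{equation}\label{h0}
h_0=xy+O_*(R^{-\alpha})|w|^2,\qquad\partial_yh_0=x+O_*(R^{-\alpha})|w|.
\end{equation}

\pa{Departure}
Let $s_1:=s_0+4L$. After each unit of time, discard the solutions with $|x|>\kappa$. By (C1) and (C2), we are left with a family parametrized by $x(s_1)\in[-\kappa,\kappa]$, on which $|y(s_1)|\le\max\{|x(s_1)|,\eta^3\}$.

Choose $\tau_0$ so that $W(s_1-\tau_0)$ lies on the tail $t\to-\infty$ of $W$ and has $x=\kappa$. Put $s_2:=2\tau_0-s_1$, so that $s_2-s_1\le300\alpha\log(1/\eta)$. For $\tau\in[\tau_0,\tau_0+R^2]$, take the solution for which $w(s_1)$ and $W(s_1-\tau)$ have the same coordinate $x\asymp\kappa$. Let $\zeta:=\partial_\tau\mathbf y$.

By (C2), $\|\zeta\|=O(1)$ on $[s_0,s_1]$ and $\|\zeta(s_0)\|=O(\eta^4)$. Apply Lemma~\ref{lem:avg} and Gronwall's lemma to the closed system of the passive components of $\zeta$. Since its Jacobian is $O_*(R^{-\alpha})$, these components are $O(\eta^{1/4})$ up to time $s_1$. By (\ref{h}),
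\begin{equation}\label{h1}
|h(s_1)|+|\delta h(s_1)|=O(L^2\chi\kappa)=o(\chi).
\end{equation}
Thus $h_0$ and $D_wh_0\,\delta w$ are $O(\eta^{1/4})$ at time $s_1$. By (\ref{h0}), $\partial_yh_0\asymp\kappa$ when $|y|\le x\asymp\kappa$. It follows that $w-W(\cdot-\tau)$ and $\delta w+W'(\cdot-\tau)$ are $O(\eta^{1/4}/\kappa)$ at time $s_1$.

On $[s_1,s_2]$ we use Lemma~\ref{lem:avg} and Gronwall's lemma, first for $w$ and then for $\zeta$. We lose at most a factor $CL^2e^{3\Gamma(s_2-s_1)}\le CL^2\eta^{-900\Gamma\alpha}$. If $\alpha$ is below an absolute constant, we obtain on $[s_1,s_2]$
\begin{equation}\label{core}
w=W(t-\tau)+O(\eta^{1/5}),\qquad\delta w=-W'(t-\tau)+O(\eta^{1/5}),
\end{equation}
and the passive components of $\zeta$ are $O(\eta^{1/5})$. In particular $|w|<2$. Integrating the equations for $\varphi_\en$ and $\delta\varphi_\en$, we also get (\ref{Zen}) on $[s_0,s_2]$, and $\|\zeta\|=O(1)$ there.

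On $W$ we have $g\nu_\en E_*=B'/2$. We integrate (\ref{h}) and its derivative along $\zeta$ over $[s_1,s_2]$, using (\ref{Zj}), (\ref{h1}), (\ref{core}) and $\int_{s_1}^{s_2}|w|=O(1)$. Extending the main integral to $\mathbb R$ costs $O(L\chi\kappa^2)$. By (\ref{FT}) the result is
\begin{equation}\label{Mel}
h(s_2)=\M(\tau)+o(\chi),\qquad\delta h(s_2)=\M'(\tau)+o(\chi),
\end{equation}
where, summing over the clocks with $\nu_j\le L$ and freezing $g$ and $g_\rho$,
\[
\M(\tau):=-\frac{g_\rho}{2g^3}\sum_j\nu_j\Phi(2\nu_j)\Im\left(Z_j^0e^{-2\ii\sg\nu_j(\tau-s_0)}\right).
\]
Indeed, the background and the spent modes contribute only $O(\omega^{-1}+L\chi^3)$ to $P_{\rm lo}$.

\pa{Choice of the time of the pulse}
The clocks have $2\nu_{l,1}=2R^{l-k+\alpha k}(1+o(1))$, and the exponents belong to $\alpha\mathbb Z$. Let $\nu$ be the largest of these numbers not exceeding $3$. Then $\nu\ge R^{\alpha-1}$, and the next one is at least $R^\alpha$. Its level is $(1-\alpha)k+O(1)$, so this clock and the preceding one are present. With $\phi:=\nu\tau+\text{const}$, we can write
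\[
\M=M_0\left(\sin\phi+f(\phi)+f_1(\phi)\right),\qquad f(\phi)=\sum_{n\ge1}b_n\sin(\gamma_n\phi+\phi_n).
\]
Here $|M_0|\asymp\chi$. The finite sum $f$ collects the slower clocks, so that $\gamma_n=R^{-n}(1+o(1))$ and $b_n\asymp_*R^{-n(1-\alpha)}$. The faster clocks give $|f_1|+|f_1'|\le R^{-10}$, by the decay of $\Phi$.

For real $\xi$, let $\vartheta(\xi)=O_*(R^{\alpha-1})$ be the small solution of $\sin\vartheta+f(2\pi\xi+\vartheta)=0$. Let $\tau(\xi)$ be the time at which $\phi=2\pi\xi+\vartheta(\xi)$. For each integer $n$ we have
\begin{equation}\label{zero}
\begin{gathered}
|\M'|\ge\chi/C\quad\text{on }I_n:=[\tau(n)-R^{-3},\tau(n)+R^{-3}],\\
\M\text{ has opposite signs and modulus}\ge\chi/C\text{ at the ends of }I_n .
\end{gathered}
\end{equation}
Implicit differentiation gives $\vartheta'=O_*(R^{\alpha-2})$ and
\[
(\cos\vartheta+f')\vartheta''=\vartheta'^2\sin\vartheta-(2\pi+\vartheta')^2f''.
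\]
Hence $|\vartheta''|\asymp_*R^{\alpha-3}$ wherever $|\sin(\gamma_1\phi+\phi_1)|\ge1/2$. Since $R/\nu\le R^{2-\alpha}$, this holds on some $\xi$-interval $\Xi$ of length $R/4$ such that $I_n\subset[\tau_0,\tau_0+R^2]$ for all integers $n\in\Xi$.

We use van der Corput's inequality \cite[Theorem 2.2]{GK}: if a real function satisfies $\Lambda\le|F''|\le C_*\Lambda$ on an interval of length $N\ge1$, then the sum of $e^{\ii F(n)}$ over its integers is $O_*(N\Lambda^{1/2}+\Lambda^{-1/2})$. Let $\Theta$ be a combination of the $\Theta_i$, $i\in\mathcal I$, with fixed integer coefficients, not all zero. These at most four frequencies are of the order of distinct powers of $R$, so $R\le|\Theta|\le R^{2-\alpha/3}$ for large $R$. For $F=\Theta\tau(\xi)$ we have $\Lambda\asymp_*|\Theta|R^{\alpha-3}/\nu$, which lies between $R^{\alpha-2}/3$ and $R^{-\alpha/3}$. Therefore
\[
\frac1R\sum_{n\in\Xi\cap\mathbb Z}e^{\ii\Theta\tau(n)}=O_*(R^{-\alpha/6}).
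\]
By Weyl's criterion, the points $(\Theta_i\tau(n)+\psi_i)_{i\in\mathcal I}$ become equidistributed modulo $2\pi$ as $R\to\infty$, uniformly in $k$ and in the frozen state. So for large $R$ there is $n\in\Xi$ at which all the sines have the prescribed signs and modulus at least $3/4$. Since $\Theta_i\le R^2$, their modulus is at least $1/2$ on all of $I_n$. From now on $\tau\in I_n$.

\pa{Return}
Let $s_3:=s_2+4L$. By (\ref{core}), at time $s_2$ we have $y<0$ and $|x|<|y|<\kappa_1$, for some $\kappa_1=O(\kappa)$. Follow each solution by unit steps, and stop when $|x|\ge\kappa_1$ or when $s_3$ is reached. Let $\widehat x(\tau)$ be the final value of $x$, truncated to $[-\kappa_1,\kappa_1]$. By (C1), the function $\widehat x$ is continuous and $w=O(\kappa)$ until we stop. By (\ref{h}), $h$ changes by $o(\chi)$ in the meantime.

Consider the two ends of $I_n$. By (\ref{Mel}) and (\ref{zero}), there $h$ keeps opposite signs and $|h|\ge\chi/C$, and so $|w|^2\ge\chi/C$. Thus $|y|$ cannot keep halving until $s_3$, and there is a first step at which $|x|>|y|$. At this step $y<0$ and $|x|\le9|y|$, so $h$ has the sign of $xy$ by (\ref{h}) and (\ref{h0}). Afterwards $x$ keeps its sign and grows. Hence $\widehat x$ has opposite signs, and modulus larger than $\eta^3$, at the two ends of $I_n$.

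Choose a subinterval on which $|\widehat x|\le\eta^3$, with the values $\eta^3$ and $-\eta^3$ at its ends. On it (C1) gives $|y(s_3)|\le\eta^3$ and
\[
|w(t)|\le C\left(2^{-(t-s_2)}\kappa+\eta^3\right)\qquad\forall t\in[s_2,s_3].
\]
In particular (\ref{Zen}) extends to $[s_0,s_3]$.

Suppose that $\zeta(s_3)$ is not in the cone. By (C2) it is not in the cone at any earlier step, and $\|\zeta(t)\|\le C\,1.001^{t-s_2}$. Then (\ref{h}) shows that $\delta h$ changes by $O(L\chi\kappa)=o(\chi)$ on $[s_2,s_3]$, and that $\delta h(s_3)=O(\eta^2)$. This contradicts $|\delta h(s_2)|\ge\chi/C$. So the nonzero vector $\zeta(s_3)$ is in the cone, and the subfamily is admissible at time $s_3$.
\end{proof}

\subsubsection*{From one stage to the next}

We return to the unscaled time $t$. For a tolerance $\epsilon\le1/4$, consider the conditions
\begin{equation}\label{H}
\begin{aligned}
|\log(J_j/\eta_l)|&\le1/4+\epsilon&&\text{for a clock }(l,1),\\
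\log(J_j/\eta_l^4)&\le\epsilon&&\text{for a spent mode }(l,i),\\
\log(E_j/\eta_l^4)&\le\epsilon-C_1\omega_l(t_\infty-t)&&\text{for a spent companion }(l,*),\\
|\log J_j+\eta_l^{-\alpha}|&\le\epsilon&&\text{for a seed }(l,i).
\end{aligned}
\end{equation}
By (\ref{Ksize}), they imply the corresponding inequalities of $\B_k$ with a margin. Let $\epsilon_k:=\sum_{l=k_0-1}^{k-1}\eta_l^\alpha=o(1)$. We say that a family is \emph{ready for stage $k$} if it is admissible at time $t_k$ and, at that time,
\begin{itemize}
\item conditions (\ref{H}) hold with $\epsilon=\epsilon_k$,
\item the ladder modes satisfy the last of these conditions with $l=k$,
\item $|E_\en-\eta_k|\le\eta_{k+1}$.
\end{itemize}

\begin{prop}[One stage]\label{prop:stage}
Let $k_0\le k<\bar k$. Consider a family that is ready for stage $k$, whose solutions satisfy
\begin{equation}\label{past}
E_{l,1}\ge e^{-\epsilon_k}\eta_l/6,\qquad\sum_j\lambda_jE_j\le3e^{\epsilon_k}\omega_{l+1}\qquad\text{on }[t_l,t_{l+1}],\quad k_0\le l<k .
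\end{equation}
Then there is a family with the same properties for $k+1$. Its initial data are those of one member of the given family, plus a component in the mode $(k+1,*)$ with $E_{k+1,*}(0)\le\exp(-\eta_{k+1}^{-\alpha})$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:step} repeatedly, and then let the engine rest. The stage consists of $O(\eta^{-1-3\alpha})$ steps and quiet intervals, so the errors in (\ref{incr}) add up to $O(\eta^{6\alpha})$.

We always prescribe $U_0>0$. By Lemma~\ref{lem:slow} and Proposition~\ref{prop:ex}, conditions (\ref{H}) then persist with $\epsilon=\epsilon_k+O(\eta^{2\alpha})$. Put $\theta:=R^{-\alpha}$ and $\mathcal N:=\sum_{i=2}^Re_i/i$. By (\ref{Pi}), at each step
\begin{equation}\label{N}
\Delta\mathcal N=\eta U_1e_1e_2+O(\eta^{1+9\alpha}),\qquad\Delta(e_1+\dots+e_R)=O(\eta^{1+9\alpha}).
\end{equation}
We shall keep $\mathcal N\le\theta/R+o(1)$, and hence $e_2+\dots+e_R\le\theta+o(1)$ and $|e_1-1|\le2\theta+o(1)$. Thus at the beginning of each step all inequalities of $\B_k$ hold with a margin. By Lemma~\ref{lem:avg} and Lemma~\ref{lem:slow}(a) the solutions are safe, and the next step can be made.

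The decisions below are made by looking at one member of the current family. On the other members each $\log e_i$ differs by $O(\eta^3)$.

\pa{Transfer}
Initially $\log e_i=-\eta^{-\alpha}+O(L)$ for $2\le i\le R$. A mode with $e_i\le\eta$ affects the others only within the error of (\ref{incr}).

In phase $1$ we prescribe $U_1>0$, until $e_2\ge2\theta/R$. Each step increases $\log e_2$ by at least $\eta/C$. So the phase has $O(\eta^{-1-\alpha})$ steps, and the sum of $\eta e_2$ over them is $O(1)$. Hence $\log e_3,\dots,\log e_R$ change by $O(1)$.

For $i=2,\dots,R-1$, in phase $i$ we prescribe $U_i>0$, until $e_i\le\eta^4$. If $i=2$, we also prescribe $U_1>0$ when $\mathcal N<\theta/R$, and $U_1<0$ otherwise. If $i\ge3$, we also prescribe $U_{i-1}>0$ and $U_1<0$. We claim that throughout phase $i$
\begin{equation}\label{phase}
\mathcal N=\frac\theta R+o(1),\qquad e_j\le2\eta^4\ \ (2\le j<i),\qquad\log e_j=-\eta^{-\alpha}+O(L)\ \ (j\ge i+2).
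\end{equation}
As long as (\ref{phase}) holds, each step gives
\[
\Delta\log\frac{e_{i+1}}{e_i}=\eta U_i\,i(i+1)\frac\theta R+o(\eta),
\]
with the additional term $-2\eta U_1e_1$ if $i=2$. By (\ref{ai}), the total is at least $\eta/C$. The ratio $e_{i+1}/e_i$ starts at $\exp(-\eta^{-\alpha}+O(L))$ and is $O(\eta^{-4})$ until the phase ends. So the phase has $O(\eta^{-1-\alpha})$ steps.

Since $e_{i+1}\le C\min\{1,e_{i+1}/e_i\}$, the sum of $\eta e_{i+1}$ over the phase is $O(L)$. This preserves the third condition in (\ref{phase}). The second is preserved because our signs give $\Pi_{k,j}\le O(\eta)$ for $2\le j<i$. The first follows from (\ref{N}), by the rule for $U_1$ if $i=2$, and because $e_2\le2\eta^4$ if $i\ge3$. The claim follows by induction on the steps.

All phases together take a time $O(L\eta^{-1-\alpha}/\omega)\le\eta^\alpha T_k$. At their end
\begin{equation}\label{end}
E_{k+1,1}=\eta_{k+1}(1+o(1)),\qquad E_{k,i}\le3\eta^5\quad(2\le i<R).
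\end{equation}

\pa{Rest}
For the remainder of the stage, after each interval of length $1/\omega$ we pass to an admissible subfamily. These intervals are quiet, so (\ref{end}) persists. Let $u^\circ$ be the solution with $x=0$ at the last of these times. By (C1), its $|y|$ has at least halved at every such step, so that $E_{k,*}(t_{k+1})\le2^{-\omega T_k}$. On the other hand,
\[
C_1\omega(t_\infty-t_{k+1})\le2C_1R^{-1/2}\omega T_k .
\]
Hence, with the modes classified as in stage $k+1$, the solution $u^\circ$ satisfies at time $t_{k+1}$ the three conditions listed in the definition of readiness, with tolerance $\epsilon_k+O(\eta^{2\alpha})$. It also lies in $\B_{k+1}$, with a margin and with $z_{k+1,*}=0$, on all of $[t_k+\eta^\alpha T_k,t_{k+1}]$.

\pa{The new companion}
Let $N:=\omega_{k+1}T_k$. Choose $t^*\in[t_k+\eta^\alpha T_k,t_k+2\eta^\alpha T_k]$ such that $\omega_{k+1}(t_{k+1}-t^*)$ is an integer; this integer is at least $N/2$. By (\ref{past}) and (\ref{sums}), along $u^\circ$ we have
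\[
\int_0^{t^*}\sum_j\lambda_jE_j\,dt\le C_*R^{-\alpha}N .
\]
In the coordinates $\rho$ and $\log z_j+\ii\sg\lambda_jt$, with the maximum norm, system (\ref{z}) has Jacobian $O_*(\sum\lambda_jE_j)$. So for large $R$ its Gronwall factor on $[0,t^*]$, even after multiplication by $\lambda_{k+1,*}$, is at most $M:=e^{N/100}$.

Let $z^\circ$ solve the real-linear equation (\ref{z}) for the mode $(k+1,*)$, with the coefficient $gP$ of $u^\circ$. Choose $z^\circ(0)$ of modulus one so that $z^\circ(t^*)/z_{k+1,1}(t^*)$ has $y=0$ and $x>0$. Then $M^{-1}\le|z^\circ|\le M$ on $[0,t^*]$.

Add to the data of $u^\circ$ the position and velocity that correspond to $\xi z^\circ(0)$, where $|\xi|\le M^{-10}$. This meets the required bound on $E_{k+1,*}(0)$. The new mode enters $\sigma(0)$ and $P$ quadratically. By Gronwall's lemma, on $[0,t^*]$ the $\xi$-derivatives of the old coordinates are $O(M^3|\xi|)$, and $\partial_\xi z_{k+1,*}=z^\circ+O(M^6\xi^2)$. So at time $t^*$, in the coordinates of stage $k+1$, we have a curve through $u^\circ$ whose tangent vectors lie in the cone, and on which $x$ covers $[-M^{-12},M^{-12}]$.

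From $t^*$ to $t_{k+1}$ we apply (C1) and (C2) for stage $k+1$, discarding after each unit $1/\omega_{k+1}$ the solutions with $|x|>\eta_{k+1}^3$. The curve always passes through $u^\circ$ and has its tangent vectors in the cone. Hence all its coordinates, including $\log E_{k,*}$, stay within $O(\eta_{k+1}^3)$ of those of $u^\circ$, and in particular it stays in $\B_{k+1}$. Since $2^{N/2}M^{-12}\ge1$, it is admissible at time $t_{k+1}$.

On all of $[0,t_{k+1}]$, the old energies and $\sum\lambda_jE_j$ have changed by factors $1+O(\eta^3)$. The same holds for the $J_j$ at time $t_{k+1}$. As $\epsilon_{k+1}-\epsilon_k=\eta^\alpha$, the new family is ready for stage $k+1$, and satisfies (\ref{past}) with $k+1$ in place of $k$.
\end{proof}

\subsubsection*{Conclusion of the proof of Theorem~\ref{thm:main}}

\pa{Initial data}
We give the background the data $(v_0,v_1)$. All other non-companion modes start with $u_j(0)=0$. Their velocities are chosen so that, when $\sigma=\sigma_0$,
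\[
E_{l,1}(0)=\eta_l\quad(k_1\le l\le k_0),\qquad E_{l,i}(0)=\exp(-\eta_l^{-\alpha})\quad(k_0\le l\le\bar k,\ 2\le i\le R).
\]
We let the datum of $(k_0,*)$ vary along a line through the origin, chosen so that $w(0)$ is tangent to the $x$-axis. The other coordinates depend on this datum only quadratically, through $\sigma(0)$. A segment of this line is therefore a family ready for stage $k_0$.

Iterating Proposition~\ref{prop:stage}, for every $\bar k$ we obtain a solution with these data, with $E_{l,*}(0)\le2\exp(-\eta_l^{-\alpha})$ for $l>k_0$, and with
\begin{equation}\label{final}
E_{l,1}\ge\eta_l/12,\qquad\sum_j\lambda_jE_j\le6\omega_{l+1}\qquad\text{on }[t_l,t_{l+1}],\quad k_0\le l<\bar k .
\end{equation}
On $[t_l,t_{l+1}]$ its coordinate $\rho$ is within $o(1)$ of that of a solution in $\B_l$. So $\sigma=\sigma_0+o(1)$ on $[0,t_{\bar k}]$, by (\ref{sigma}).

\pa{Regularity of $u$}
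Fix $l$. On $[0,t_l]$ the function $P$ is bounded independently of $\bar k\ge l$. By (\ref{EXY}), there $E_j(t)\le C_lE_j(0)$ for all modes. By Ascoli's theorem and a diagonal argument, along a sequence $\bar k\to\infty$ every mode converges locally uniformly on $[0,t_\infty)$.

Since $\eta_l^{-\alpha}=R^{\alpha^2l}$, for all $r>0$ and $s>\alpha^{-2}$ the series $\sum_jE_j\exp(r\lambda_j^{1/s})$ converges uniformly in $\bar k$ and locally uniformly in time. Hence the limit solves the equation and satisfies (\ref{final}) for all $l\ge k_0$.

We return to the original time. As $c$ is bounded above and below, $t_\infty$ corresponds to a time $T=O(t_\infty)$, and we obtain a solution $u$ with the regularity (\ref{th:reg}). If $k_0$ is large, then $T<\varepsilon$, and $\sigma$ stays in the region where $m$ was not modified. Also (\ref{th:near}) holds, because the modes outside the background have total initial energy $O(\eta_{k_1})$.

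\pa{Blow-up of $u$}
By (\ref{final}), during stage $l$ we have
\[
|A^{\beta}\dot u|^2+|A^{\beta+1/2}u|^2\ge\frac1C\,\lambda_{l,1}^{4\beta}E_{l,1}\ge\frac1C\,R^{(4\beta-\alpha)l}.
\]
For $\beta>\alpha/4$ this tends to infinity with $l$, which is (\ref{th:bu}).\qed

\end{document}
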